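\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Escape on average for the Weil--Petersson flow]{Full dimension for escape on average\\ of Weil--Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathcal M_{g,n}$, where $3g-3+n\ge2$, be the moduli space of Riemann surfaces with the Weil--Petersson metric, and let $0<\delta\le1$. We prove that at every point the directions whose geodesic rays lose exactly the proportion $\delta$ of their mass form a set of full Hausdorff dimension. In particular this holds for the rays that diverge on average, in contrast with the Teichm\"uller flow and with homogeneous flows.
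\end{abstract}

\maketitle

\section{Introduction}

In what follows $\T$ is the Teichm\"uller space of a surface of genus $g$ with $n$ punctures, where $3g-3+n\ge2$, equipped with the Weil--Petersson (WP) metric. As in \cite{BMW}, we fix a finite index subgroup $\Gamma$ of the mapping class group that acts freely on $\T$, and work with the finite cover $M=\T/\Gamma$ of moduli space. Our results then descend to $\mathcal M_{g,n}$. Let $\varphi_t$ be the geodesic flow, $m$ the Liouville probability measure on $T^1M$, and $\gamma_v$ the maximal geodesic with initial vector $v$. The metric is incomplete, so $\gamma_v$ need not be defined for all time.

For $0<\delta\le1$ let $E_\delta$ be the set of $v\in T^1\T$ such that $\gamma_v$ is defined on $[0,\infty)$ and
$$
\lim_{T\to\infty}\frac1T\int_0^TF(\varphi_tv)\,dt=(1-\delta)\int F\,dm\qquad\text{for all }F\in C_c(T^1M).
$$
Thus $E_1$ consists of the vectors whose rays {\sl diverge on average}: they spend an asymptotically zero proportion of time in each compact subset of $M$. Burns, Masur and Wilkinson \cite{BMW} proved that the flow is ergodic, so each $E_\delta$ has measure zero.

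For the other classical flows on noncompact spaces of finite volume, such sets are also known to be small in dimension. Guan and Shi \cite{GS} proved that on every homogeneous space of finite volume the points that diverge on average under a one-parameter subgroup have positive Hausdorff codimension. For the flows on the space of lattices studied in \cite{KKLM}, losing a proportion $\delta$ of the mass costs a codimension at least proportional to $\delta$. See \cite{RV} for manifolds of pinched negative curvature. For the Teichm\"uller flow, Masur \cite{Ma} bounded the dimension of the divergent directions in a Teichm\"uller disk by $1/2$. For divergence on average the exact answer is known, and we quote it for comparison.

\begin{thm}[\cite{AAEKMU,AM}]\label{teich}
For a quadratic differential $q$, the set of angles $\phi$ for which the Teichm\"uller geodesic of $e^{i\phi}q$ diverges on average has Hausdorff dimension $1/2$.
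\end{thm}

Much less is known for the WP flow. Brock, Masur and Minsky \cite{BMM1} observed that almost every ray is recurrent. Modami \cite{Mo} constructed uncountably many divergent rays with filling ending laminations from a given point. Burns, Masur, Matheus and Wilkinson \cite{BMMW} showed that the flow mixes at most polynomially fast. We are not aware of any determination of the dimension of $E_\delta$. This leaves two natural questions: does a dimension drop as in Theorem \ref{teich} hold for the WP flow, and how does the dimension of $E_\delta$ depend on $\delta$?

\smallskip

We fix some notation. The WP distance is `$\dist$', $[x,y]$ is the geodesic segment from $x$ to $y$, and $B(x,r)$ is a closed ball. Hausdorff dimension is denoted by `$\dim$', and
$$D:=6g-7+2n$$
is the dimension of a unit sphere $T^1_x\T$. We write $A\ll B$ if $A\le CB$ for a constant $C$.

Our main theorem answers both questions.

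\begin{thm}\label{main}
For every $0<\delta\le1$, every $x_0\in\T$ and every non-empty open set $U\subset T^1_{x_0}\T$,
$$\dim(E_\delta\cap U)=D.$$
\end{thm}

Marstrand's slicing theorem (see \cite[Chapter 7]{Fa}) now gives the following.

\begin{cor}
The vectors whose WP rays diverge on average form a subset of $T^1M$ of full Hausdorff dimension $2D+1$.
\end{cor}

The assumption $3g-3+n\ge2$ is necessary. If $3g-3+n=1$, then visits to a small neighborhood of a cusp have bounded duration, and $E_1$ is empty. We also stress that the rays we construct are recurrent. We do not determine the dimension of the set of rays that eventually leave every compact set.

\smallskip

Theorem \ref{main} will be deduced from a statement about finite geodesic segments. Put
$$
\varrho(x):=\min\big(c_0,\ \operatorname{sys}(x)^{1/2}\big),\qquad K_\rho:=\{x\in\T:\varrho(x)\ge\rho\}\quad(0<\rho\le c_0).
$$
Here $\operatorname{sys}$ is the hyperbolic systole, and $c_0\le1/2$ is a constant, chosen in \S\ref{wp}, for which $\varrho$ is $1$-Lipschitz. For a unit vector $w$ we write $w^0$ for its footpoint and $w^\pm:=\gamma_w\big(\pm\varrho(w^0)/10\big)$. Convex sets are always assumed to be closed and non-empty.

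\begin{defn}\label{defs}
Let $\gamma:[0,l]\to\T$ be a unit speed geodesic segment.

{\rm(a)} We say that $\gamma$ {\sl $\theta$-joins} a unit vector $w_1$ to a unit vector $w_2$ if it begins within $\theta$ of $w_1^0$, ends within $\theta$ of $w_2^0$, and passes within $\theta$ of both $w_1^+$ and $w_2^-$.

{\rm(b)} We say that $\gamma$ is {\sl $\Lambda$-contracting} if $u(0)\le e^{-\Lambda}u(l)$ whenever $Q\subset\T$ is convex and $u(t)=\dist(\gamma(t),Q)$ is nondecreasing with $u(l)\le1$.
\end{defn}

For $x\ne y$ let $\Jac(x,y)$ be the density at $y$ of the volume in polar coordinates about $x$, so that
\begin{equation}\label{polar}
d\vol=\Jac\big(x,\gamma_v(t)\big)\,dt\,dv,\qquad v\in T^1_x\T.
\end{equation}
For a geodesic segment $I$ let $m_I$ be the probability measure on $T^1M$ given by normalized length along $I$. Fix a dense sequence $(F_i)_{i\ge1}$ in the unit ball of $C_c(T^1M)$ with the supremum norm, and set $\|\nu\|:=\sum_i2^{-i}\left|\int F_i\,d\nu\right|$. On measures of mass at most one this norm metrizes vague convergence.

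\begin{thm}\label{blocks}
Let $v_0\in T^1_{x_0}\T$, let $0<\theta\le r\le\varrho(x_0)/10$ and $0<\ve<1$, and let $\nu$ be either $m$ or the zero measure. Then there exist $L,\Lambda\ge1/\ve$ and a finite set $\Psi\subset\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] For $\psi\in\Psi$ the segment $[x_0,\psi x_0]$ $\theta$-joins $v_0$ to $\psi v_0$, and its length lies in $[L,L+r]$.
\item[(ii)] For $\psi\in\Psi$, $x\in B(x_0,r)$ and $y\in B(\psi x_0,r)$, the segment $[x,y]$ is $\Lambda$-contracting and $\|m_{[x,y]}-\nu\|\le\ve$.
\item[(iii)] If $\Jac_r(\psi)$ denotes the maximum of $\Jac(x,y)$ over $x,y$ as in {\rm(ii)}, then
$$\sum_{\psi\in\Psi}\Jac_r(\psi)^{-1}\ge e^{-\ve\Lambda}.$$
\end{itemize}
\end{thm}

The proof rests on the observation of \cite{BMMW} that the geodesics staying near the boundary for time $T$ have measure at least a negative power of $T$. Such slow excursions are known to produce exceptional sets of full dimension for interval maps with a neutral fixed point \cite{JJOP}. In our setting the difficulty is to concatenate the excursions without losing control of the Jacobian, because near the boundary the curvature is neither bounded nor bounded away from zero. We surround each excursion by two short hyperbolic stretches, found by a stopping time argument. Between these stretches the concatenated geodesic is extremely close to the original one. Along the stretches it need not be, and there we use a polynomial bound for how near a geodesic can come to the boundary (Proposition \ref{depth}).

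Section \ref{reduction} deduces Theorem \ref{main} from Theorem \ref{blocks}. Section \ref{aux}, which does not depend on it, collects facts on the WP metric, shadowing and Jacobians. The stopping time argument is in Section \ref{measure}, the depth estimate is in Section \ref{depthsec}, and the two are combined in Section \ref{proof}.

\section{Theorem \ref{blocks} $\Rightarrow$ Theorem \ref{main}}\label{reduction}

We build a Cantor set of directions and estimate its dimension through its density, as in \cite{Mc}. Besides Theorem \ref{blocks} we use Lemmas \ref{shadow} and \ref{jac}(a) below.

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{blocks}]
Fix $v_0\in U$. Choose $0<r\le\varrho(x_0)/10$ so small that distinct points of $\Gamma x_0$ are more than $7r$ apart, and that every geodesic issuing from $x_0$ and passing within $2r$ of $v_0^+$ has its initial vector in $U$. Put $\theta=\kappa r/3$, where $\kappa=\kappa(\varrho(x_0))$ is as in Lemma \ref{shadow}.

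We choose a sequence of families $\Psi_i$ as in Theorem \ref{blocks}, with parameters $\ve_i\le1/2$, $\nu_i$, $L_i$, $\Lambda_i$, such that $\ve_i\to0$ and
\begin{equation}\label{slow}
L_k=o\Big(\sum_{i<k}L_i\Big),\qquad \Lambda_k=o\Big(\sum_{i<k}\Lambda_i\Big),\qquad
\frac{\sum_{i\le k}L_i\nu_i}{\sum_{i\le k}L_i}\to(1-\delta)m.
\end{equation}
To do so, take for each $j\ge2$ the two families with $\ve=1/j$ and $\nu\in\{0,m\}$. Form a finite string of copies of them in which the copies with $\nu=0$ contribute a proportion $\delta+O(1/j)$ of the sum of the numbers $L$. Repeat the $j$-th string $n_j$ times before passing to the next one. If $n_j$ grows fast enough, then \eqref{slow} holds.

For a word $\omega=(\psi_1,\dots,\psi_k)\in\Psi_1\times\dots\times\Psi_k$ put $y_0=x_0$ and $y_i=\psi_1\cdots\psi_ix_0$. Let $P(\omega)\subset T^1_{x_0}\T$ be the compact set of initial vectors of the segments $[x_0,y]$ with $y\in B(y_k,r)$.

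\smallskip
{\it The sets $P(\omega)$ are nested and disjoint.} Let $y\in B(y_k,r)$. By (i), Lemma \ref{shadow} applies to the vectors $\psi_1\cdots\psi_iv_0$ and to $Q=[x_0,y]$. Hence $[x_0,y]$ contains a point $z_i\in B(y_i,r)$ for each $i$; we take $z_0=x_0$ and $z_k=y$. In particular $P(\omega)\subset P(\omega')$ for every prefix $\omega'$ of $\omega$. By convexity $[x_0,y_1]$ lies within $r$ of $[x_0,y]$, so $\dist(v_0^+,[x_0,y])\le2r$ and $P(\omega)\subset U$.

Applied to prefixes, the same argument shows that $[x_0,y_i]$ passes within $r$ of $y_{i-1}$. Therefore
\begin{equation}\label{steps}
L_i-2r\le\dist(x_0,y_i)-\dist(x_0,y_{i-1})\le L_i+r.
\end{equation}
It follows that the points $z_i$ occur in order and are at least $1$ apart. Each $[z_{i-1},z_i]$ is a $\Gamma$-translate of a segment as in (ii).

Suppose that two words differ only in their last letter, and let $y_k\ne y_k'$ be their endpoints. By \eqref{steps} the distances of $y_k$ and $y'_k$ from $x_0$ differ by at most $3r$. If a geodesic issuing from $x_0$ met both $B(y_k,r)$ and $B(y_k',r)$, we would get $\dist(y_k,y_k')\le7r$, which is impossible. Thus the sets $P(\omega)$ for distinct words of equal length are disjoint.

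\smallskip
{\it Their size.} By Lemma \ref{jac}(a), applied at the points $z_i$, we have $\Jac(x_0,y)\le C^k\prod_i\Jac_r(\psi_i)$ for all $y\in B(y_k,r)$, where $C$ depends only on $x_0$. Computing the volume of $B(y_k,r)$ by \eqref{polar}, we see that the spherical measure of $P(\omega)$ satisfies
\begin{equation}\label{size}
|P(\omega)|\gg C^{-k}\prod_{i\le k}\Jac_r(\psi_i)^{-1}.
\end{equation}
Next, the distance to $[x_0,y_k]$ is a convex function on $[x_0,y]$ that vanishes at $x_0$ and is at most $r$ at $y$. Hence it is nondecreasing, and by (ii) its value at $z_1$ is at most $e^{-\Lambda_2-\dots-\Lambda_k}$. Since $\dist(x_0,z_1)\ge1$, comparison with a Euclidean triangle bounds the angle between the two segments by twice this number. Writing $A_k=\Lambda_1+\dots+\Lambda_k$, we get
$$
\diam P(\omega)\le\Delta_k:=4e^{\Lambda_1-A_k}.
$$

\smallskip
{\it The limit set.} Each infinite word determines a unique vector $v\in U$ lying in $P(\omega)$ for all its prefixes $\omega$. The geodesic $\gamma_v$ meets all the balls $B(y_i,r)$. By \eqref{steps} it is a ray, and it is a concatenation of segments $I_i$ of length $L_i+O(1)$ with $\|m_{I_i}-\nu_i\|\le\ve_i$. As $L_i\to\infty$, \eqref{slow} gives $v\in E_\delta$.

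Now choose the letters $\psi_i\in\Psi_i$ independently, with probabilities proportional to $\Jac_r(\psi_i)^{-1}$, and let $\mu$ be the law of $v$. By (iii) and \eqref{size}, the probability of a word $\omega$ of length $k$ is
$$
\ll C^k\exp\Big(\sum_{i\le k}\ve_i\Lambda_i\Big)\,|P(\omega)|=e^{o(A_k)}|P(\omega)|,
$$
since $\ve_i\to0$ and $\Lambda_i\to\infty$. Let $B$ be a ball in $T^1_{x_0}\T$ of radius $s$, where $\Delta_k\le s<\Delta_{k-1}$. The sets $P(\omega)$ of level $k$ that meet $B$ are disjoint and lie in the concentric ball of radius $2s$. Hence $\mu(B)\ll e^{o(A_k)}s^D$. By \eqref{slow} we have $A_k\sim A_{k-1}\le\log(1/s)+O(1)$, and so $\mu(B)\le s^{D-o(1)}$ as $s\to0$. The mass distribution principle gives $\dim(E_\delta\cap U)=D$.
\end{proof}

\section{Auxiliary facts}\label{aux}

\subsection{The WP metric}\label{wp}
We use the following known results. Implied constants depend only on $M$.

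\begin{itemize}
\item[(W1)] The metric is K\"ahler with negative sectional curvature, any two points of $\T$ are joined by a unique geodesic, and the completion of $\T$ is CAT(0); see \cite{W1,W2}. Consequently $\exp_x$ is a diffeomorphism from a star-shaped open set onto $\T$. Norms of Jacobi fields, the distance between two geodesics, and the distance from a geodesic to a convex set are convex functions of time.

\item[(W2)] Let $\alpha$ be a simple closed curve with length function $\ell_\alpha$. Put $f=\ell_\alpha^{1/2}$ and $\lambda=\operatorname{grad}f$, and let $J$ be the complex structure. Then $f$ is convex along geodesics, and uniformly on $\{f\le1\}$,
\begin{equation}\label{wolpert}
|\lambda|^2=\frac1{2\pi}+O(f^6),\qquad
\nabla_v\lambda=\frac3f\langle J\lambda,v\rangle J\lambda+O(f^3|v|);
\end{equation}
see \cite{W2} and \cite[\S3]{W3}. We fix $c_0\le1/2$ so that $|\lambda|\le1$ on $\{f\le2c_0\}$. Then $\varrho$ is $1$-Lipschitz.

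\item[(W3)] Each $K_\rho/\Gamma$ is compact, by Mumford's criterion. The volume of $\{\varrho<s\}/\Gamma$ is comparable to $s^4$ for $s\le c_0$; see \cite[\S6]{BMW} and \cite[\S2]{BMMW}.

\item[(W4)] The flow is defined for all time $m$-almost everywhere and is ergodic. There is $\beta>0$ such that the curvature tensor satisfies $\|R\|+\|\nabla R\|\ll\varrho^{-\beta}$, and such that $\|d_v\varphi_t\|\ll s^{-\beta}$ whenever $0\le t\le1$ and $\gamma_v([-t,t])\subset K_s$.
\end{itemize}

The statements in (W4) are the conclusion and hypotheses IV and VI of \cite[Theorem 3.1]{BMW}, which are verified there for $M$. They are phrased there in terms of the distance to the boundary, which is at least $\varrho$. The derivative bound is stated for complete geodesics; these are dense, so it extends by continuity.

Given a curve $\alpha$ and a unit speed geodesic $\gamma$, we define along $\gamma$
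$$
a=\langle\lambda,\dot\gamma\rangle=\dot f,\qquad b=\langle J\lambda,\dot\gamma\rangle,\qquad\sigma=(a^2+b^2+f^4)^{1/2}.
$$
The next lemma is a form of the Clairaut-type relations in \cite{BMW,BMMW}.

\begin{lem}\label{ode}
There is a constant $C_1$ such that, as long as $f\le2c_0$,
$$
\Big|\frac d{dt}\sigma^{-1/2}\Big|\le C_1\qquad\text{and}\qquad\Big|\frac d{dt}(f^3b)\Big|\le C_1f^6.
$$
\end{lem}

\begin{proof}
Since $J$ is parallel, \eqref{wolpert} gives $\dot a=3b^2/f+O(f^3)$ and $\dot b=-3ab/f+O(f^3)$. The second estimate follows at once. Moreover $\sigma\dot\sigma=a\dot a+b\dot b+2f^3a=O(\sigma f^3)$. As $f\le\sigma^{1/2}$, we get $|\dot\sigma|\ll\sigma^{3/2}$, which is the first estimate.
\end{proof}

\subsection{Convexity and shadowing}
The next three lemmas express the hyperbolicity of the thick part. For WP geodesics, arguments of this kind go back to \cite{BMM1}.

\begin{lem}\label{convex}
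For each $\rho$ there is $\kappa=\kappa(\rho)\in(0,\rho]$ with the following property. If $w^0\in K_\rho$, $Q$ is convex and $\dist(w^\pm,Q)\le u$ for both signs, then
$$\dist(w^0,Q)\le u-\kappa\min(u,1).$$
\end{lem}

\begin{proof}
Put $h=\varrho(w^0)/10$. The ball $B(w^0,2h)$ is convex and lies in $K_{\rho/2}$, so the curvature on it is at most $-k^2$ for some $k=k(\rho)>0$.

Assume first that $u\le h/10$. Move $w^\pm$ to their nearest points in $Q$ along geodesics parametrized by $\zeta\in[0,1]$. Let $\gamma_\zeta:[-1,1]\to\T$ be the geodesic between the moving points; its speed is at least $0.9h$. The field $Z=\partial_\zeta\gamma_\zeta$ satisfies $|Z|\le u$. Its normal part is a Jacobi field, so $|Z^\perp|''\ge k_1^2|Z^\perp|$ with $k_1=0.09k\rho$. Hence
$$
|Z^\perp(t)|\le u\,\frac{\cosh(k_1/2)}{\cosh k_1}=:(1-\kappa_1)u\qquad\text{for }|t|\le1/2.
$$
Consider the curve $\zeta\mapsto\gamma_\zeta(t(\zeta))$ that starts at $w^0$ and is orthogonal to all the $\gamma_\zeta$. It has $|t'(\zeta)|\le u/(0.9h)\le1/9$, so its length is at most $(1-\kappa_1)u$. It ends on $\gamma_1$, which lies in $Q$.

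If $u>h/10$, apply the first case to the closed $(u-h/10)$-neighborhood of $Q$, which is convex. This gives $\dist(w^0,Q)\le u-\kappa_1h/10$. So $\kappa=\kappa_1\rho/100$ works in both cases.
\end{proof}

\begin{lem}\label{contract}
A geodesic segment that spends time at least $t$ in $K_\rho$ is $\kappa(t-2)/2$-contracting, where $\kappa=\kappa(\rho)$.
\end{lem}

\begin{proof}
Let $u$ be as in Definition \ref{defs}(b). There are at least $(t-2)/2$ times $t'\in[1,l-1]$, pairwise at least $1$ apart, with $\gamma(t')\in K_\rho$. As $u$ is nondecreasing and at most $1$, Lemma \ref{convex} gives $u(t')\le(1-\kappa)u(t'+1)$ for each of them.
\end{proof}

\begin{lem}\label{shadow}
Let $0<r\le1$ and $\theta\le\kappa r/3$, where $\kappa=\kappa(\rho)$. Let $w_0,\dots,w_k$ be unit vectors with footpoints in $K_\rho$, and suppose that for each $i\ge1$ some segment $\theta$-joins $w_{i-1}$ to $w_i$. Then for every convex set $Q$,
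$$
\max_i\dist(w_i^0,Q)\le\max\big(r,\ \dist(w_0^0,Q),\ \dist(w_k^0,Q)\big).
$$
\end{lem}

\begin{proof}
Otherwise the maximum $u$ on the left exceeds $r$ and is attained at some $0<i<k$. By convexity all the joining segments lie within $u+\theta$ of $Q$. Hence $\dist(w_i^\pm,Q)\le u+2\theta$, and Lemma \ref{convex} gives $u\le u+2\theta-\kappa r<u$.
\end{proof}

\subsection{Jacobians}
Note that $\Jac(x,\gamma_v(t))$ is increasing in $t$, since spheres in $\T$ are convex.

\begin{lem}\label{jac}
For each $\rho$ there is a constant $C$ such that the following holds for all $0<s\le\rho/2$.
\begin{itemize}
\item[(a)] If $y\in[x,z]\cap K_\rho$ is at distance at least $1$ from $x$ and from $z$, then $\Jac(x,z)\le C\Jac(x,y)\Jac(y,z)$.
\item[(b)] If $x,y\in K_\rho$ and $[x,y]\subset K_s$, then $\Jac(x,y)\le s^{-C(1+\dist(x,y))}$.
\item[(c)] If $[p,q]\subset K_s$, $1\le\dist(p,q)\le1/s$, and $p',q'$ are within $\eta\le s/4$ of $p,q$ respectively, then $|\log\Jac(p',q')-\log\Jac(p,q)|\le\eta s^{-C}$.
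\end{itemize}
\end{lem}

\begin{proof}
(a) Consider the two normal Jacobi tensors along $[x,z]$ that vanish at $x$ and at $z$, normalized as in polar coordinates. Their Wronskian is constant. Evaluating its determinant at $x$ and $z$ shows that $\Jac$ is symmetric, and evaluating it at $y$ gives
$$\Jac(x,z)=\Jac(x,y)\Jac(y,z)\det(A_x+A_z).$$
Here $A_x,A_z\ge0$ are the shape operators at $y$ of the spheres centered at $x$ and $z$. The curvature is bounded on $B(y,\rho/2)$, so Riccati comparison bounds $A_x$ and $A_z$ in terms of $\rho$.

(b) The segment extends by $\rho/2$ at both ends inside $K_s$. Cut it into pieces of length at most $\rho/2$ and apply (W4) to each piece. The claim follows because $\Jac(x,\gamma_v(t))\le\|d_v\varphi_t\|^D$.

(c) In this paragraph $C$ may increase from line to line. Let $\gamma_\zeta:[0,1]\to\T$, $\zeta\in[0,1]$, be the geodesics whose endpoints move at constant speed along $[p,p']$ and $[q,q']$. They lie in $K_{s/2}$, and their lengths satisfy $1/2\le l_\zeta\le2/s$. The field $Z=\partial_\zeta\gamma_\zeta$ satisfies $|Z|\le\eta$. By the Jacobi equation and (W4), $|Z''|$ and hence also $|Z'|$ are at most $\eta s^{-C}$.

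Take an orthonormal frame that is parallel along $[p,p']$ and along each $\gamma_\zeta$. Its covariant $\zeta$-derivative is bounded by $\int_0^1\|R(\dot\gamma_\zeta,Z)\|\,dt\le\eta s^{-C}$. Therefore the matrix $\mathsf R$ of $R(\cdot,\dot\gamma_\zeta)\dot\gamma_\zeta$ in this frame satisfies $\|\partial_\zeta\mathsf R\|\le\eta s^{-C}$.

Let $Y''+\mathsf RY=0$ with $Y(0)=0$ and $Y'(0)=\mathrm{Id}$. Then the Jacobian of $\gamma_\zeta$ is $l_\zeta^D\det Y(1)$. The matrix $A=Y'Y^{-1}$ is symmetric and solves $A'+A^2+\mathsf R=0$. So $H=\partial_\zeta A$ satisfies
$$(Y^{\mathsf T}HY)'=-Y^{\mathsf T}(\partial_\zeta\mathsf R)Y,\qquad H(0^+)=0.$$
By convexity $\|Y(t')Y(t)^{-1}\|\le1$ for $t'\le t$, and hence $\|H\|\le\sup\|\partial_\zeta\mathsf R\|$. Finally, $\partial_\zeta\log\det Y(1)=\int_0^1\operatorname{tr}H\,dt$ and $|\partial_\zeta l_\zeta|\le2\eta$.
\end{proof}

\section{Long excursions and a measure estimate}\label{measure}

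We now produce a polynomially large set of orbit segments with prescribed statistics. Each has a middle part $[0,t_2]$ of length about $S$, and two end parts $[t_1,0]$ and $[t_2,t_3]$ of length about $\sqrt S$.

\begin{prop}\label{family}
Let $0<\ve<1$ and $\nu\in\{0,m\}$. There are $\rho,\tau>0$ and arbitrarily large $S$ for which there exist times $t_1<0<t_2<t_3$ with
$$|t_1|\le2\sqrt S,\qquad S/4\le t_2\le2S,\qquad t_3-t_2\le2\sqrt S,$$
and a Borel set $G\subset T^1M$ with $m(G)\ge S^{-20}$, such that every lift $v$ of a vector in $G$ has the following properties.
\begin{itemize}
\item[(a)] $\gamma_v([t_1,t_3])\subset K_{S^{-4}}$, and $\gamma_v(t)\in K_\rho$ for $t\in\{t_1,0,t_2,t_3\}$.
\item[(b)] The time that $\gamma_v$ spends in $K_\rho$ is at least $\tau S$ during $[0,t_2]$, and at least $\tau\sqrt S$ during each of $[t_1,0]$ and $[t_2,t_3]$.
\item[(c)] $\|m_{\gamma_v[0,t_2]}-\nu\|\le\ve$.
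\end{itemize}
\end{prop}

\begin{proof}
We consider only vectors whose orbits are defined for all time. Choose $\rho$ so small that the vectors over $K_{2\rho}$ have measure greater than $1/2$, and that every probability measure giving them mass at most $\ve/2$ has norm at most $\ve$. Put $\xi=\ve/10$ and $\tau=\xi/8$. Given $v$, the {\sl thick time} of an interval is the measure of the set of $t$ in it with $\gamma_v(t)\in K_{2\rho}$.

Call a closed interval a {\sl buffer} if it has length at most $\sqrt S$ and thick time at least $\xi\sqrt S/4$. An interval of length at most $S$ and thick time at least $\xi S/2$ contains a buffer, as one sees by cutting it into $\lceil\sqrt S\,\rceil$ equal parts. Shrinking a buffer if necessary, we always assume that $\gamma_v$ is in $K_{2\rho}$ at both of its endpoints.

\smallskip
{\it The case $\nu=0$.} Let $s<\rho$ be small. Following \cite{BMMW}, let $V\subset T^1M$ be the set of vectors for which some curve has $f\le s$ and $a^2+b^2\le s^4$. Their footpoints have volume $\gg s^4$ by (W3). Over each footpoint, $V$ contains all unit vectors whose projection to the plane spanned by $\lambda$ and $J\lambda$ has length at most $s^2$. These have spherical measure $\gg s^4$, because $\dim_{\mathbb R}\T\ge4$. Thus $m(V)\gg s^8$.

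On $V$ we have $\sigma^{-1/2}\ge3/(4s)$. By Lemma \ref{ode}, $f\le\sigma^{1/2}\le2s$ for $|t|\le T:=1/(4C_1s)$. So $[-T,T]$ has zero thick time for every $v\in V$, and $m(V)\gg T^{-8}$.

For $v\in V$ let $S(v)$ be the least $S\in\{1,2,4,\dots\}$ such that both $[-S,0]$ and $[0,S]$ have thick time at least $\xi S$. By Birkhoff's theorem $S(v)$ is finite almost everywhere, and clearly $S(v)>T$. The sum of $S^{-9}$ over the powers of two exceeding $T$ is at most $2T^{-9}$, which is less than $m(V)$ when $s$ is small. Hence for some $S>T$ the set $G'=\{v\in V:S(v)=S\}$ has measure at least $S^{-9}$. As $s\to0$ we obtain arbitrarily large $S$.

For $v\in G'$ choose $-S\le e_1<e_2<0<e_3<e_4\le S$ so that each of $[e_1,e_2]$, $[e_2,0]$, $[0,e_3]$, $[e_3,e_4]$ has thick time exactly $\xi S/2$. By the minimality of $S(v)$, one of $[-S/2,0]$ and $[0,S/2]$ has thick time less than $\xi S/2$. Therefore $e_3-e_2\ge S/2$. Take a buffer in $[e_1,e_2]$ and a buffer in $[e_3,e_4]$. The gap between them has length at least $S/2$, and its thick time lies between $\xi S$ and $2\xi S$.

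\smallskip
{\it The case $\nu=m$.} By Birkhoff's theorem, for every large integer $S$ there is a set $G'$ of measure at least $1/2$ on which the following holds. Each of $[-S,-S/2]$, $[-S/2,S/2]$, $[S/2,S]$ has thick time at least $S/4$, and $\|m_{\gamma_v[-t,t']}-m\|\le\ve$ for all $t,t'\ge S/4$. Take a buffer in each of the two outer intervals. Again the gap has length at least $S/2$ and thick time at least $\xi S$.

\smallskip
{\it Conclusion in both cases.} If $\varrho(\gamma_v(t))<S^{-4}$ for some $|t|\le S$, then $\varrho<2S^{-4}$ during a time interval of length $S^{-4}$. By (W3) and the invariance of $m$, such vectors have measure $\ll S\cdot S^{-16}\cdot S^4=S^{-11}$. We discard them from $G'$.

Round the four endpoints of the buffers to the nearest multiples of $1/S$. For large $S$ the corresponding points of $\gamma_v$ stay in $K_\rho$, and thick times change by at most $1$. There are at most $(2S^2+1)^4$ possible quadruples. So one quadruple occurs on a subset of $G'$ of measure at least $S^{-20}$. Apply the flow to this subset so that the gap starts at time $0$, and call the result $G$.

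Properties (a) and (b) hold by construction, and so does (c) when $\nu=m$. When $\nu=0$, the thick time makes up a proportion at most $5\xi=\ve/2$ of the gap, and (c) follows from the choice of $\rho$.
\end{proof}

\section{A depth estimate}\label{depthsec}

It is known that a WP segment of bounded length with thick endpoints can come very close to the boundary only by twisting many times about a short curve; see \cite{W1,BMM2,Mo,H}. We need a polynomial version of this principle. We measure twisting by a $1$-form which, up to a bounded factor, is Wolpert's Fenchel--Nielsen gauge \cite{W2}.

\begin{prop}\label{depth}
There is $c_1>0$ such that the following holds for all $N\ge1/c_0$. If $x$ and $y$ are joined by a piecewise smooth path of length at most $N$ inside $K_{1/N}$, then $[x,y]\subset K_{c_1/N^3}$.
\end{prop}

\begin{proof}
Fix a curve $\alpha$, and let $f$ and $\lambda$ be as in (W2). All implied constants are independent of $\alpha$. Let $\chi\ge0$ be a smooth function equal to $1$ on $[0,c_0]$ and to $0$ on $[2c_0,\infty)$. Define $1$-forms on $\T$ by
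$$\vartheta_0=f^{-3}\langle J\lambda,\cdot\,\rangle,\qquad\vartheta=\chi(f)\,\vartheta_0.$$
On $\{f\le2c_0\}$, formula \eqref{wolpert} gives
$$
(\nabla_v\vartheta_0)(w)=-\frac3{f^4}\Big(\langle\lambda,v\rangle\langle J\lambda,w\rangle+\langle J\lambda,v\rangle\langle\lambda,w\rangle\Big)+O(|v||w|).
$$
The main term is symmetric in $v$ and $w$, so it does not contribute to $d\vartheta_0$. Hence $|d\vartheta|\ll1$ on all of $\T$.

The integral of $\vartheta$ along the given path is $O(N^4)$. Join $x$ to every point of the path by a geodesic. By the convexity of norms of Jacobi fields, the resulting cone has area at most $N^2$. Its boundary consists of the path and the segment $\gamma=[x,y]$. By Stokes' theorem,
\begin{equation}\label{twist}
\Big|\int_\gamma\vartheta\Big|\ll N^4.
\end{equation}

Let $f_0$ be the minimum of $f$ on $\gamma$, attained at time $t_0$. We must show that $f_0\gg N^{-3}$, and we may assume that $f_0<1/(2N)$. Then $t_0$ is an interior time, so $a(t_0)=0$. The times with $f\le2c_0$ form an interval $I$ of length at most $N$. At its endpoints $\sigma^{-1/2}\le1/f\le N$. Hence Lemma \ref{ode} gives
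\begin{equation}\label{speed}
\sigma(t_0)\gg N^{-2}.
\end{equation}

Put $b_0=b(t_0)$. Since $f$ is monotone on each side of $t_0$, Lemma \ref{ode} also gives $f^3b=f_0^3b_0+O(Nf^6)$ on $I$. Therefore
$$
\int_\gamma\vartheta=\int_I\chi(f)\frac{f^3b}{f^6}\,dt=f_0^3b_0\int_I\frac{\chi(f)}{f^6}\,dt+O(N^2).
$$
For a time $f_0$ after $t_0$ we have $f\le2f_0<1/N\le c_0$. During this time $\gamma$ cannot reach $y$, and $\chi(f)=1$. So the last integral is $\gg f_0^{-5}$, and \eqref{twist} yields $|b_0|\ll N^4f_0^2$. It follows that $\sigma(t_0)\le|b_0|+f_0^2\ll N^4f_0^2$. Together with \eqref{speed} this gives $f_0\gg N^{-3}$.
\end{proof}

\section{Proof of Theorem \ref{blocks}}\label{proof}

\begin{proof}[Proof of Theorem \ref{blocks}]
Apply Proposition \ref{family} with $\ve/2$ in place of $\ve$. Its conclusions persist when $\rho$ is decreased, so we may assume that $\rho\le\varrho(x_0)/2$. Put $\theta'=\kappa(\rho)\theta/9$. Then $\theta'\le\min(\theta/3,\rho/2)$, and Lemma \ref{shadow} applies with $(\theta',\theta/3)$ in place of $(\theta,r)$. Below, constants may depend on all the data except $S$ and $v$, and $S$ is taken large.

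\smallskip
{\it Step 1: closing up.} By ergodicity some forward orbit is dense in $T^1M$. So there is a finite piece of orbit that starts very close to $v_0$, later comes very close to every vector over $K_\rho$, and still later ends very close to $v_0$. Lifting its subsegments, we obtain for every unit vector $w$ over $K_\rho$ a segment that $\theta'$-joins a $\Gamma$-translate of $v_0$ to $w$, and one that $\theta'$-joins $w$ to a $\Gamma$-translate of $v_0$. We call these segments {\sl connectors}. They have bounded length and lie in a fixed set $K_{\rho'}$.

For every vector in $G$ we can therefore choose a lift $v\in T^1\T$ and an element $\psi=\psi(v)\in\Gamma$ such that connectors $\theta'$-join $v_0$ to $\varphi_{t_1}v$, and $\varphi_{t_3}v$ to $\psi v_0$. There are countably many options, so the choice can be made measurably. Lemma \ref{shadow} applies to the four vectors
\begin{equation}\label{chain}
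v_0,\quad\varphi_{t_1}v,\quad\varphi_{t_3}v,\quad\psi v_0.
\end{equation}
Taking $Q=[x_0,\psi x_0]$, we find that all four footpoints lie within $\theta/3$ of $Q$. By convexity the connectors lie within $\theta/3+\theta'$ of $Q$. So $v_0^+$ and $\psi v_0^-$ lie within $\theta$ of $Q$, that is, $[x_0,\psi x_0]$ $\theta$-joins $v_0$ to $\psi v_0$.

\smallskip
{\it Step 2: the middle part.} Let $x\in B(x_0,r)$ and $y\in B(\psi x_0,r)$, and put $u(t)=\dist(\gamma_v(t),[x,y])$. By Lemma \ref{shadow}, applied to \eqref{chain}, and by convexity, $u\le r$ on $[t_1,t_3]$. For each $t\in[0,t_2]$ the convex function $u$ is nondecreasing on $[t,t_3]$ or nonincreasing on $[t_1,t]$. We apply Lemma \ref{contract} to $\gamma_v[t_2,t_3]$ in the first case, and to the reverse of $\gamma_v[t_1,0]$ in the second. By Proposition \ref{family}(b) this gives
$$
u(t)\le\eta:=e^{-c\sqrt S}\qquad\text{for }0\le t\le t_2,
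$$
with a constant $c>0$.

Put $p=\gamma_v(0)$ and $q=\gamma_v(t_2)$, and let $p'$ and $q'$ be their nearest points on $[x,y]$. The connectors have bounded length, and $|t_1|$ and $t_3-t_2$ lie in $[\tau\sqrt S,2\sqrt S]$. Hence
\begin{equation}\label{ends}
1\le\dist(x,p')\le3\sqrt S,\qquad1\le\dist(q',y)\le3\sqrt S.
\end{equation}
Also $|\dist(p',q')-t_2|\le2\eta$. So $x,p',q',y$ occur in this order, and $S/5\le\dist(x,y)\le3S$.

By convexity, $[p',q']$ and $[p,q]$ are within $\eta$ of each other at proportional parameters. Thus, over any fixed compact subset of $M$, their tangent vectors become uniformly close as $S\to\infty$. Together with \eqref{ends} and Proposition \ref{family}(c), this gives $\|m_{[x,y]}-\nu\|\le\ve$. It also shows that $[x,y]$ spends time at least $\tau S/2$ in $K_{\rho/2}$. By Lemma \ref{contract} it is $\Lambda$-contracting with
$$\Lambda:=c'S$$
for a constant $c'>0$. This proves (ii) for every $\psi(v)$.

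\smallskip
{\it Step 3: the Jacobian.} By Lemma \ref{jac}(c) with $s=S^{-4}$, we have $\Jac(p',q')\le2\Jac(p,q)$.

The first connector, the segment $\gamma_v[t_1,0]$ and a few short arcs in $K_{\rho/2}$ form a path from $x$ to $p'$. It has length at most $S^4$ and lies in $K_{S^{-4}}$. By Proposition \ref{depth}, $[x,p']\subset K_{c_1S^{-12}}$. Now Lemma \ref{jac}(b) and \eqref{ends} give $\log\Jac(x,p')\ll\sqrt S\log S$. The same bound holds for $[q',y]$.

We apply Lemma \ref{jac}(a) at $p'$ and $q'$, which lie in $K_{\rho/2}$, and maximize over $x$ and $y$. The result is
\begin{equation}\label{key}
\Jac_r\big(\psi(v)\big)\le e^{C\sqrt S\log S}\,\Jac\big(\gamma_v(0),\gamma_v(t_2)\big).
\end{equation}

\smallskip
{\it Step 4: counting.} Fix $\psi$, and let $W_\psi$ be the set of chosen lifts $v$ with $\psi(v)=\psi$. We bound its measure using Step 2 with $[x,y]=[x_0,\psi x_0]$.

The footpoint $p$ of any $v\in W_\psi$ lies in $K_\rho$ and within $\eta$ of the initial piece of $[x_0,\psi x_0]$ of length $3\sqrt S$. Such points are covered by $O(\sqrt S)$ balls of radius $\rho/2$ centered in $K_\rho$, so they have volume $\ll\sqrt S$.

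Now fix such a point $p$; this also fixes $p'$. For $v\in W_\psi\cap T^1_p\T$, the point $q'$ comes after $p'$, at a distance within $2\eta$ of $t_2$. Hence all the corresponding points $q$ lie within $6\eta$ of one of them, say $q_0\in K_\rho$. It follows that $\gamma_v([t_2,t_2+\rho/4])\subset B(q_0,\rho/2)$ for all these $v$. This ball has bounded volume. By \eqref{polar}, the monotonicity of $\Jac$ and \eqref{key},
$$
|W_\psi\cap T^1_p\T|\ll e^{C\sqrt S\log S}\Jac_r(\psi)^{-1}.
$$
The sets $W_\psi$ together project onto $G$. Integrating over $p$ and summing over the elements $\psi$ that occur, we get
$$
S^{-20}\le m(G)\ll\sqrt S\,e^{C\sqrt S\log S}\sum_\psi\Jac_r(\psi)^{-1}.
$$

All the distances $\dist(x_0,\psi x_0)$ lie in $[S/5,3S]$, which is covered by $O(S)$ intervals $[L,L+r]$ with $L\ge S/5$. Keep the interval that contributes most to the sum. We obtain a finite set $\Psi$ that satisfies (i) and (ii), and for which
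$$
\sum_{\psi\in\Psi}\Jac_r(\psi)^{-1}\ge e^{-C'\sqrt S\log S}.
$$
Since $\Lambda=c'S$, for large $S$ the right-hand side is at least $e^{-\ve\Lambda}$, and $L,\Lambda\ge1/\ve$. This proves (iii) and completes the proof.
\end{proof}

\end{document}
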